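# Robust non-computability of dynamical systems on compact domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the non-computability of a basin of attraction can survive all small perturbations when the phase space is compact. We show that it can, already in the lowest possible dimensions. For some finite $r$ there is a non-empty $C^r$-open set of diffeomorphisms of the disc in which every map has a hyperbolic sink whose basin computes the halting problem. The same holds for vector fields on the closed three-dimensional ball. It follows that non-computable basins occur for a positive-measure set of polynomial vector fields on the ball, and on an open and dense subset of the absolute Newhouse domain of a surface. The proof constructs a planar map that simulates itself at a smaller scale, in such a way that the simulated copy is always less perturbed than the original.

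## 1. Introduction

This paper is concerned with the basins of attraction of the systems
$$x'=f(x)\qquad\text{and}\qquad x_{k+1}=f(x_k) \tag{1}$$
on a compact domain. We ask whether their non-computability is exceptional or typical.

The basin of a hyperbolic sink can be non-computable, even for a computable analytic system [Zho09, GZ15]. Graça and Zhong [GZ24] showed that this can persist under $C^1$-small perturbations, for a map of $\mathbb R^3$ and a vector field on $\mathbb R^7$. They also showed that basins are computable for structurally stable flows on a compact planar disc. They suggested that global stability and compactness are decisive for computability.

Their examples use the unbounded space in an essential way. Configurations of a Turing machine are placed at integer points, so that every error can be rounded off. In a compact space the configurations must accumulate, and any fixed perturbation eventually exceeds the distance between them.

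Turing machines can be simulated on compact manifolds [Moo91, CMPP21, CR24], but those constructions give no control over nearby systems. The available evidence has pointed against robustness. On a compact domain, computations that tolerate noise recognize only decidable languages [AB01, BGH13], and noise makes invariant measures computable [BGR12]. In the logistic family, universal computation has measure zero [RY26]. Moore [Moo98] conjectured that no finite-dimensional system capable of universal computation is stable under perturbations or generic.

We show that compactness is no obstruction. Our first result concerns flows (the precise statement is in Section 4).

**Theorem A.** *There is a non-empty $C^r$-open set of vector fields on the closed three-dimensional ball, each of which has a sink with a non-computable basin of attraction.*

This set contains an open set of polynomial vector fields of some fixed degree. Dimension three is optimal, by the planar theorem of [GZ24]. We deduce Theorem A from its discrete-time counterpart, which is the core of the paper (Section 3).

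**Theorem B.** *There is a non-empty $C^r$-open set of diffeomorphisms of the closed disc, each of which has a sink with a non-computable basin of attraction.*

The third result shows that the phenomenon fills a classical region of chaotic dynamics (Section 5).

**Theorem C.** *The surface diffeomorphisms that have a periodic sink with a non-computable basin contain an open and dense subset of the absolute Newhouse domain.*

Here $r$ is finite but large, so Theorems A and B also hold in the $C^\infty$ topology. We make no claim about the $C^1$ topology, and we do not claim that these systems are structurally stable.

The proof uses the difference between a perturbation and noise: a perturbed map makes the same mistake each time it visits the same place. We build a map whose orbits use this fact to cancel their own errors. The map simulates a small copy of itself, and it is an *attracting* fixed point of the resulting renormalization. A computation can therefore move to a new copy at each step, and its errors decay geometrically.

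Several ideas are borrowed. Error correction through self-simulation is due to Gács [Gác01], and our use of self-reference follows [DRS12]. Cancelling unknown systematic errors by composite sequences is standard in quantum control [BHC04, KV09]. Storing a tape in two real coordinates goes back to Moore [Moo91], and contracting towards digit values is used in [GCB08]. The new ingredients are a cancellation theorem for arbitrary smooth errors (Proposition 3.1) and an interpreter that forces errors to repeat (Proposition 3.2).

## 2. Preliminaries

### 2.1. Computable analysis

Let $W$ be a proper open subset of a compact domain $\Omega$, and put $d_W(p)=\operatorname{dist}(p,\Omega\setminus W)$. As in [GZ15, GZ24], $W$ is computable if $d_W$ is. Let $\mathbf H$ be the set of $i$ such that the $i$th Turing machine halts on the blank tape.

We say that $W$ *computes the halting problem* if an oracle machine decides $\mathbf H$ from approximations to $d_W$ at rational points. Such a set is not computable. The oracle machine is given no other information about the dynamical system.

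### 2.2. Dynamical systems built from gates

The *gates* are the following maps of $(x,y)$, together with their inverses:
$$\sigma=(-y,x),\quad B=(x,2y),\quad U=(x+y,y),\quad T=(x,y+1),\quad M=\Big(x,\frac y{1+y}\Big).$$
A *letter* is a gate, the identity, or one of four *tests* $\mathsf s_\pm$ (split) and $\mathsf m_\pm$ (merge). Tests act as the identity. The domain of a letter is $[-128,128]^2$, restricted to $|y|\le 1/2$ for $M^{\pm1}$ and to $\pm y\ge1/8$ for $\mathsf s_\pm$ and $\mathsf m_\pm$.

A *machine* is a finite directed graph without loops whose edges are labelled by letters, subject to two rules.

- A node with several outgoing edges has exactly two, labelled $\mathsf s_+$ and $\mathsf s_-$.
- A node with several incoming edges has exactly two, labelled $\mathsf m_+$ and $\mathsf m_-$.

An edge $e:v\to v'$ with label $\tau$ and domain $D_e$ sends $(v,p)$ to $(v',\tau(p))$ for $p\in D_e$. This defines an injective partial map. A *perturbation* $h=(h_e)$ replaces $\tau$ by $\tau\circ(\mathrm{id}+h_e)$. We put $\|h\|_r=\max_e\|h_e\|_{C^r}$.

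Words are executed from left to right. The *frames* of $w=\tau_1\tau_2\cdots$ are the maps $\Phi_k=\tau_{k-1}\circ\dots\circ\tau_1$. Write $\Phi^*h=(D\Phi)^{-1}h\circ\Phi$. If the $k$th letter is perturbed by $h_k$, the first-order *error* of $w$ is
$$E(w)=\sum_k\Phi_k^*h_k,\qquad\text{so that}\qquad E(w_1w_2)=E(w_1)+w_1^*E(w_2). \tag{2}$$
Changing coordinates by $\mathrm{id}+\Psi_v$ at each node $v$ adds to $h_e$, to first order, the *coboundary*
$$(\partial\Psi)_e=\Psi_v-\tau^*\Psi_{v'}.$$

A machine $\mathcal A$ *simulates* a machine $\mathcal B$ if the following data are given. Each node $v$ of $\mathcal B$ has a node of $\mathcal A$ and an affine chart $\iota_v$. Each edge $e:v\to v'$ with label $\tau$ has a path between the corresponding nodes, followed by all points of $\iota_v(D_e)$, whose word $w$ satisfies $w\circ\iota_v=\iota_{v'}\circ\tau$.

A perturbation $h$ of $\mathcal A$ then *induces* the error $(\mathcal Lh)_e=\iota_v^*E(w)$ on $\mathcal B$. Simulations compose, and by (2) they take coboundaries to coboundaries. In auxiliary machines we allow other compact domains $D_e$.

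### 2.3. Stacks

For digits $d_i\in\{-1,0,1\}$ put $\langle d_1\cdots d_k\rangle=\sum_i d_i16^{1-i}$. A coordinate holds the *stack* $d_1\cdots d_k$ with *tail* $t$ if it equals $\langle d_1\cdots d_k\rangle+16^{-k}t$ and $|t|\le4$.

Pushing $d$ is the map $y\mapsto d+y/16$. To pop, we test the signs of $y\pm1/2$ and undo the push. Pushes of distinct digits can end at a common node, by the same tests used as merges. These operations use only $B^{\pm1}$, $T^{\pm1}$ and tests, and stay in the interiors of their domains. Conjugation by $\sigma$ gives a stack in $x$.

Tape symbols are coded by digit blocks of equal length. The symbols $d\in\{-1,0,1\}$ are coded by $d0\cdots0$.

**Lemma 2.1.** *Let $F$ be a length-preserving bijection of words that is computable in linear space. Some machine turns the $x$-stack $\vdash w\dashv$ into $\vdash F(w)\dashv$, starting and ending with an empty $y$-stack. It leaves both tails unchanged and never increases the total length of the stacks.*

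*Proof.* By Lange, McKenzie and Tapp [LMT00], a reversible one-tape Turing machine computes $F$ in place between the end markers. In Bennett's normal form [Ben73], each instruction either moves the head or rewrites a symbol. Instructions leaving a common state read distinct symbols, and instructions entering a common state write distinct symbols.

Keep the tape to the left of the head in $y$, and the rest in $x$. Each instruction is then a pop followed by a push, and the two conditions give the two rules for machines. ∎

## 3. Proof of Theorem B – robust non-computability in the discrete-time case

**Theorem B.** *There are an integer $r$, a $C^\infty$ diffeomorphism $f_0$ of the closed disc that is the identity near the boundary, and a $C^r$-neighborhood $\mathcal U$ of $f_0$ with the following property. Every $f\in\mathcal U$ has a hyperbolic sink whose basin $W_f$ computes the halting problem.*

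Throughout, $\delta=2^{-n}$ with $n$ large, and $\iota(p)=\delta p$. Constants in $O(\cdot)$ may depend on anything except $n$ and the perturbation. An *absolute* constant depends on nothing.

### 3.1. Cancelling errors that repeat

Take two copies of the set of gates, called the unprimed and the primed side. Add three letters $C,C^{-1},I$ that act as the identity. The letter $C$ leads from the unprimed to the primed side, $C^{-1}$ leads back, and $I$ stays on the unprimed side.

A *uniform error* assigns to each letter one vector field, which is used at all its occurrences. The fields of a letter and of its inverse are unrelated, and the field of $I$ need only be defined near $0$. Let $h$ and $h'$ denote the fields of the unprimed and the primed gates. Let $\varepsilon$ be the largest $C^r$ norm of all the fields.

**Proposition 3.1.** *For every $m$ there is $r_0$ with the following property. For infinitely many $n$ there are words $w_\tau$ (one for each gate $\tau$), $w_C$ and $w_I$, and a bounded linear map $h\mapsto\Psi(h)$ into polynomial vector fields, such that for every $r\ge r_0$:*

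*(a) The word $w_\tau$ uses only unprimed gates, $w_\tau\circ\iota=\iota\circ\tau$, and*
$$\iota^*E(w_\tau)+\Psi(h)-\tau^*\Psi(h)=O(\delta^m\varepsilon).$$

*(b) The word $w_C$ avoids $I$, acts as the identity, leads to the primed side, and*
$$\iota^*E(w_C)+\Psi(h)-\Psi(h')=O(\delta^m\varepsilon).$$

*(c) The word $w_I$ uses only $I$ and unprimed gates, acts as the identity, and $\iota^*E(Iw_I)=O(\delta^m\varepsilon)$.*

*(d) The words have length $O(\delta^{-3})$. For each frame $\Phi$, the map $\Phi\circ\iota$ takes values in $[-2,2]^2$, and in $o(1)$ if the next letter is $M^{\pm1}$ or $I$. Its derivative is $O(\delta)$, and the inverse of its derivative is $O(\delta^{-3})$. Positions in the words can be named by $4n$ bits, so that letters and adjacent positions are computable in space an absolute multiple of $n$.*

*The estimates hold in $C^r$ on any fixed compact set, which for $\tau=M^{\pm1}$ must lie in $\{\pm y>-1\}$.*

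The idea is that a word acting as the identity exposes its own error. We show that such errors can be recombined at will, and that they determine almost everything up to a change of coordinates.

*Proof.* Put $j=m+10$, $Q=2j$, $K=(j+2)(Q+1)$ and $r_0=K+1$. Let $N$ be a large power of $2$, and put $z=1/N$ and $\delta=z^{Q+1}$.

**Step 1: reduction to polynomials.** For $t=2^{-k}$, the word $U_t=B^{-k}UB^k$ adds $ty$ to $x$. The word $TU_tT^{-1}U_t^{-1}$ adds $t$ to $x$. Conjugating by $\sigma$ gives a word $T_t$ that adds $t$ to $y$. Let $Z$ be a word of successive halvings that multiplies both coordinates by $z^j$.

Call *basic* the words $\sigma,B,U,M,U_z,T_z,T_\delta,C$, their inverses, and $I$. The frames of these words and of $ZZ^{-1}$ have bounded derivatives, with inverses $O(\delta^{-1})$. Their errors are therefore $O(\delta^{-2}\varepsilon)$ in $C^r$ near $0$.

We will apply these words only at distance $O(z)$ from $0$. Replace their errors by Taylor polynomials of degree $K$. By the bounds in (d), checked in Step 5, this changes the quantities in (a)–(c) by $O(z^K\delta^{-8}\varepsilon)=O(\delta^m\varepsilon)$.

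Pass to the coordinates $(X,Y)=(x,y)/z$. Then $T_z$ is the unit translation, $T_\delta$ is translation by $z^Q$, the gate $M$ is $Y\mapsto Y/(1+zY)$, and $\iota$ is multiplication by $z^Q$. Treat the coefficients of the errors as independent variables, expand in $z$, and compute modulo $z^K$.

We use the following finite list of *relators*. Each acts as the identity and starts and ends on the unprimed side.

1. The words $I$, $CC^{-1}$, $ZZ^{-1}$, and $aa^{-1}$ for the other unprimed basic words $a$.
2. Finitely many relations $\rho$ among $\sigma,B,U,T_z$, chosen in Step 4; the words $C\rho'C^{-1}$, where $\rho'$ is the primed copy of $\rho$; and $Ca'C^{-1}a^{-1}$ for $a=\sigma,B,U,T_z$.
3. The word $T_\delta^{N^Q}T_z^{-1}$.
4. The commutators of $M$ with $X\mapsto X+1$ and with $X\mapsto2X$, and the word $BMB^{-1}M^{-2}$.

Their errors lie in the space $\mathcal V$ of polynomial fields of degree at most $2K$, and have coefficients $O(\delta^{-4}\varepsilon)$.

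**Step 2: pull-backs generate all linear maps.** Let $\mathcal J$ be the rational vector space with basis
$$z^aX^{\alpha_1}Y^{\alpha_2}\partial_i,\qquad |\alpha|\le j,\quad |\alpha|-j\le a<K .$$
Let $\mathcal W$ consist of the words $g$ and $gZb$. Here $g$ is a word in $\sigma,U,U_z,M$ and their inverses, and $b$ is a word in $\sigma^{\pm1},T_z^{\pm1}$.

For $w\in\mathcal W$, define $S_w:\mathcal V\to\mathcal J$ by applying $w^*$ and dropping the terms with $|\alpha|>j$ or $a\ge K$. After $\iota^*$, the dropped part is $O(z^{Qj}+z^{K-Q})=O(\delta^{j-1})$ times the size of the input. We claim that *the convex cone generated by the $S_w$ is all of $\operatorname{Hom}(\mathcal V,\mathcal J)$.*

First we show that the fields $z^{-j}g^*\partial_i$ span $\mathcal J$. The words $U,U_z,M$ act unipotently on $\mathcal J$. Taking logarithms and using $\sigma$, we see that the span is stable under brackets with $\mathfrak{sl}_2$, with $zY\partial_X$ and with $zY^2\partial_Y$. In particular it contains $z^a\partial_i$ for all $a\ge-j$.

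Suppose the span contains $z^a$ times all homogeneous fields of degree $k$. Then it contains
$$[zY^2\partial_Y,\;z^aX^k\partial_Y]=-2z^{a+1}X^kY\partial_Y .$$
The homogeneous fields of degree $k+1$ form the sum of two non-isomorphic irreducible $\mathfrak{sl}_2$-modules: the divergence-free fields, and the multiples of $X\partial_X+Y\partial_Y$. The field $X^kY\partial_Y$ lies in neither, so it generates both. By induction the span is $\mathcal J$.

If the claim fails, some non-zero linear form
$$\phi(S)=\sum_{\alpha,i}\phi_{\alpha,i}\big(S(X^{\alpha_1}Y^{\alpha_2}\partial_i)\big)$$
is non-negative on all $S_w$. Let $d$ be the largest $|\alpha|$ with some $\phi_{\alpha,i}\neq0$. Let $b$ be a rotation $R\in\langle\sigma\rangle$ followed by translation by $p\in\mathbb Z^2$. Then $\phi(S_{gZb})$ is a polynomial in $p$ of degree at most $d$, and its part of degree $d$ is
$$\sum_{|\alpha|=d,\;i}p^\alpha\,\phi_{\alpha,i}\big(z^{-j}g^*R^{-1}\partial_i\big).$$
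This part is non-negative, and it changes sign when $R$ is replaced by $-R$. So it vanishes. Hence each $\phi_{\alpha,i}$ with $|\alpha|=d$ vanishes on a spanning set of $\mathcal J$, a contradiction.

Choose a finite prefix-closed set $\mathcal W_0\subset\mathcal W$ that already generates the cone. Let $\Lambda$ be the additive semigroup generated by the $S_w$ with $w\in\mathcal W_0$. Every rational linear map has a positive integer multiple in $\Lambda$. It follows that $\Lambda$ is a group, because $-S=-qS+(q-1)S$.

**Step 3: cancelling observable errors.** Consider the identity word
$$\prod_{w\in\mathcal W_0}w\Big(\prod_\rho\rho^{\,n_{w,\rho}}\Big)w^{-1},\qquad n_{w,\rho}\ge0,$$
where $\rho$ runs over the relators. For any identity word $u$, formula (2) gives $E(aua^{-1})=E(aa^{-1})+a^*E(u)$. Each $aa^{-1}$ that arises is a relator. So, up to dropped terms, the error of our word is
$$\sum_\rho\Big(S^\rho+\sum_wn_{w,\rho}S_w\Big)E(\rho),$$
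with fixed $S^\rho\in\Lambda$. Since $\Lambda$ is a group, we can give the operators in parentheses any values in $\Lambda$.

Call a field *observable* if it has the form $F=\sum_\rho A_\rho E(\rho)$, where the $A_\rho$ are matrices over $\mathbb Q[z]$ that do not depend on $n$. Suppose that the $A_\rho$ take values in fields of degree at most $j$. For a suitable integer $q$, we can realize the truncations of $-qz^2A_\rho/(1-z)$.

Restrict $N$ to the infinitely many powers of $2$ with $q\mid N(N-1)$, and repeat the word $N(N-1)/q$ times. Since $N(N-1)z^2/(1-z)=1$, we obtain an identity word $\gamma_F$ with
$$\iota^*\big(E(\gamma_F)+F\big)=O(\delta^{j-1}\delta^{-4}N^2\varepsilon)=O(\delta^{j-6}\varepsilon). \tag{3}$$
It uses $C$ or $I$ only if $F$ involves their relators. Only finitely many $F$ will be needed, so one $q$ serves for all.

**Step 4: almost everything is observable.** Write $\equiv$ for equality modulo observable fields.

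Let $\Gamma$ be the affine group generated by $\sigma,B,U,T_z$. The error of each relation in $\Gamma$ is a rational linear function of the errors of the generators and their inverses. By finite dimensionality, finitely many relations have the same common kernel as all of them. These are the relations in item 2.

On this kernel, $E(g)$ depends only on $g\in\Gamma$. We show that it is a coboundary there.

- The two unit translations commute. By the discrete Poincaré lemma for polynomials, subtracting a polynomial coboundary makes $E$ vanish on $\mathbb Z^2$.
- Each $g$ conjugates a finite-index subgroup of $\mathbb Z^2$ into $\mathbb Z^2$. So $E(g)$ is periodic, hence constant.
- Subtracting the coboundary of a constant field gives $E(\sigma^2)=0$. A linear $g$ commutes with $\sigma^2=-\mathrm{id}$, so $E(g)=-E(g)=0$.

Choose the primitive linearly on the kernel, and extend it linearly to a map $h\mapsto\psi(h)$. For unprimed basic words put
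$$k_a=E(a)+\psi(h)-a^*\psi(h),\qquad\text{and put}\qquad k_C=E(C)+\psi(h)-\psi(h').$$
Modify the errors of $C^{-1}$ and of the primed words in the same way. The errors of the relators do not change.

For $a=\sigma,B,U,T_z$ and their inverses, $k_a$ vanishes on the kernel, so $k_a\equiv0$. The same holds on the primed side. The last relators of item 2 now give $k_C-a^*k_C\equiv0$. No non-zero polynomial field is $\Gamma$-invariant, so $k_C\equiv0$.

Item 3 gives
$$z^Q\sum_{i<N^Q}k_{T_\delta}(X,Y+iz^Q)\equiv0 .$$
By the formulas for sums of powers, the left side is the image of $k_{T_\delta}$ under a unipotent matrix over $\mathbb Q[z]$. Hence $k_{T_\delta}\equiv0$, and by item 1 the same holds for $T_\delta^{-1}$.

The two commutators in item 4 give $k_M\equiv\sum_if_iY^i\partial_Y$. The last relator gives $B^*k_M\equiv k_M+M^*k_M$. The field $Y^2\partial_Y$ satisfies this relation exactly, so subtract $f_2Y^2\partial_Y$. The coefficient of $Y^i$ in the relation expresses $(2^{i-1}-2)f_i$ through the lower coefficients. By induction,
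$$k_{M^{\pm1}}\equiv\pm f_2Y^2\partial_Y .$$

**Step 5: the words.** Precede each basic word $a$ treated in Step 4 by $\gamma_F$, where $F$ is the observable part of $k_a$, truncated at degree $j$. Put $\Psi=\iota^*\psi$. By (3), this gives (a) for the linear gates, (a) for $T^{\pm1}$ using $T_\delta^{\pm1}$, and (b). Since $E(I)$ is observable, it also gives (c).

To obtain $M^{\pm1}$ in the chart $\iota$, repeat the corrected gate $1/\delta$ times. Since $M$ preserves $y^2\partial_y$, the resulting words satisfy (a) except for a residual error $\pm\mu y^2\partial_y$, where $\mu$ is linear in $h$. We remove this error with a fixed composite of the gates corrected so far.

Let $A_\pm(y)=(y\pm1)/2$. The word $\rho_0=A_-MA_+M^{-1}$ is the identity on $y>-1$, and its residual error is
$$\mu\big(\tfrac12(y-1)^2-y^2\big)\partial_y=\mu\big(1-\tfrac12(y+1)^2\big)\partial_y .$$
With $q_u=1-\frac12(y+u)^2$ we have $8q_1-10q_2+4q_3=-y^2$. So the word
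$$\rho_0^8\,(T\rho_0^{-10}T^{-1})\,(T^2\rho_0^4T^{-2})\,M$$
has no residual error, and neither has its formal inverse. This completes (a).

Finally we check (d). Each word is a fixed text with nested loops of lengths at most $\delta^{-1}$, $N^2$, $N^Q$ and $O(n)$. This gives the claims on lengths and positions. Each frame is a composition of $\iota$, boundedly many maps with bounded distortion, at most one $Z$, and one frame of a basic word or of $ZZ^{-1}$. This gives the bounds on frames. ∎

### 3.2. Forcing the errors to repeat

The edges of a machine are perturbed independently, so Proposition 3.1 does not apply directly. An interpreter makes many simulated edges use the same real edges. It must still remember where it is, and the errors depend on this memory. We arrange that the dependence is affine, and remove it as follows.

**Balanced labels.** Let $w,\bar w$ be words that act as mutually inverse maps, and put $\hat w=w\bar ww\bar ww$. Each position of $w$ occurs three times in $\hat w$, and each position of $\bar w$ twice, always with the same frame. Name the position by a non-zero binary word $\pi$, and label its occurrences by
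$$(\pi,-\pi,0),\ (0,\pi,-\pi),\ (-\pi,0,\pi)\qquad\text{or}\qquad(\pi,0,0),\ (-\pi,0,0). \tag{4}$$
These labels are distinct, and those of one position add up to zero. Suppose that at each position the error is a fixed affine function of the label. Then all labels may be replaced by $0$ in computing $E(\hat w)$.

We take $\bar w_\tau=w_{\tau^{-1}}$, and we let $\bar w_C$ be $w_C$ with the two sides exchanged. Statements (a) and (b) remain true for $\hat w_\tau$ and $\hat w_C$.

**Programs.** A *program* is a machine whose nodes have distinct addresses $a(v)\in\{-1,0,1\}^{cn}$. Its tests have the small domains $\delta\cdot\{|x|\le1,\ |y\mp1|\le1/2\}$, and all norms on these domains are taken after rescaling by $\delta^{-1}$. A fixed number of nodes without incoming edges are marked as *entries*, and a fixed number without outgoing edges as *exits*.

We require an algorithm $d$, independent of $n$, that computes the labels and the other ends of the edges at $v$ from $(d,n,a(v))$, using $cn$ bits of space.

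**Proposition 3.2.** *Given $c$ and $m_1$, there is $c_1$ such that the following holds for all $m>c_1+m_1$, with $n$ and $r$ as in Proposition 3.1. There is a machine $\mathcal H$, independent of $d$, that simulates every such program. The induced error of an edge $v\to v'$ labelled $\tau$ is, in $C^r$,*
$$E_\tau\big(a(v),a(v')\big)+\text{a coboundary}+O(\delta^{m_1}\|h\|_{r+2}). \tag{5}$$
*Here $E_\tau$ is an affine function that depends only on $\tau$ and $h$, with values $O(\delta^{-c_1}\|h\|_{r+2})$. The frames of the simulation have bounded derivatives. The inverses of these derivatives, and the lengths of the paths, are $O(\delta^{-c_1})$.*

*Proof.* **Records.** A *record* is a pair consisting of a type and an address. The node $v$ is represented by $(\circ,v)$, where $\circ$ is a neutral type. We define a partial injection $\mapsto$ on records:
$$\begin{array}{ll}
\text{ordinary edge:}&(\circ,v)\mapsto(\tau,v)\mapsto(\circ,v'),\\
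\text{split:}&(\circ,v)\mapsto(\mathsf s,v),\quad(\mathsf s_\pm,v)\mapsto(\circ,v_\pm),\\
\text{merge:}&(\circ,v_\pm)\mapsto(\mathsf m_\pm,v),\quad(\mathsf m,v)\mapsto(\circ,v),\\
\text{entry, exit:}&(\mathrm{in}_v,v)\mapsto(\circ,v),\quad(\circ,v)\mapsto(\mathrm{out}_v,v).
\end{array}$$

The tape holds a record $R_1$, a zero register $R_2$, the text $d$, the number $n$, and blank work space. Consider the following operation. Add the successor of $R_1$ to $R_2$, exchange the registers, and subtract the predecessor of $R_1$ from $R_2$. Arithmetic is digitwise modulo $3$. A computation that does not finish within the work space returns $0$, and malformed tapes are left unchanged.

This is a bijection computable in linear space, and it realizes $\mapsto$. So Lemma 2.1 applies to it.

**Storage.** The current type is remembered by the node of $\mathcal H$. The rest of the tape, without its left marker, is a stack $a$ of $\ell$ digits, where $\ell$ is a multiple of $n$ determined by $c$. The number $\langle a\rangle$ is an affine function of the address.

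Let $\nu$ be the length of the labels (4), an absolute multiple of $n$. Let $\kappa$ be a power of $\delta$, chosen below, and put $\lambda=\kappa^316^{-\ell-\nu}$. The stack and the *data* $\zeta=(\xi,\eta)\in[-2,2]^2$ are stored as
$$(x,y)=(\kappa^2\langle a\rangle+\lambda\xi,\ \eta). \tag{6}$$
The chart of a node of the program is (6) with $\zeta=\delta p$.

The gates $B,T,M$ act on the data directly, and $U$ acts through $U_\lambda$. The same holds for their inverses. We write $\sigma^{-1}$ as $\sigma^3$. The letters $\sigma,C,C^{-1}$ are performed by three subroutines, each of which occurs only once in $\mathcal H$.

**Calls.** A call with label $b$ and $\beta=\langle b\rangle$ has five stages.

1. Subtract $\lambda y$ from $x$.
2. Push $b$ onto $y$. Calls with different labels merge here.
3. Add $16^\nu\lambda y$ to $x$.
4. Multiply $y$ by $\kappa^3$.
5. Multiply both coordinates by $\kappa^{-2}$, doubling them alternately.

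Now $x$ holds the stack $a$, the $y$-stack is empty, and the two tails are
$$\kappa\big((\beta,\beta)+16^{-\nu}\zeta\big).$$
After the subroutine, the five stages are undone. Popping the label selects the node to which the call returns.

The subroutine $C^{\pm1}$ pushes the type and the left marker, applies the bijection above or its inverse, and pops the marker and the new type. Its five stages have a separate copy for each type. Its labels name only a position in $\hat w_C$.

The subroutine $\sigma$ moves the symbols one at a time from $x$ to $y$, negating their digits and keeping the end marker at the bottom. It then applies the gate $\sigma$ and restores the order of the symbols by Lemma 2.1. The tails become $\kappa((-\beta,\beta)+16^{-\nu}\sigma\zeta)$, so the two shears are undone with the opposite signs. Its labels name the type, the word and the position.

**Control.** For each type $\tau$ there are nodes $A_\tau$ and $A_\tau'$.

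- For a gate $\tau$, the path from $A_\tau$ to $A'_\tau$ executes $\hat w_\tau$ on the data. For the neutral and identity types it does nothing.
- The word $B^{2n}\mathsf s_\pm B^{-2n}$ leads from $A_{\mathsf s}$ to $A'_{\mathsf s_\pm}$. The word $B^{2n}\mathsf m_\pm B^{-2n}$ leads from $A_{\mathsf m_\pm}$ to $A'_{\mathsf m}$.
- From $A'_\tau$ we execute $\hat w_C$, through nodes indexed by the current type and the position. This ends at $A_{\tau'}$, where $\tau'$ is the type of the next record.

An entry type has only the node $A'$, and an exit type only the node $A$. This defines $\mathcal H$ and the simulation.

A terminating subroutine never repeats a configuration. So each simulated edge takes $O(\delta^{-c'})$ steps, where $c'$ depends only on $c$.

**Errors.** There are two kinds of edges in $\mathcal H$.

The first kind consists of all edges outside stage 5, its reversal and the subroutines. Their letters commute with translations of $x$. As a function of the data, the frame is therefore $\Phi^0(\zeta)+(\kappa^2\langle a\rangle,0)$, where $\Phi^0$ does not depend on $a$ and $(D\Phi^0)^{-1}=O(\lambda^{-1})$.

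Expand to first order in $\kappa^2\langle a\rangle$. The error is an affine function of $\langle a\rangle$, up to a remainder
$$O(\kappa^4\lambda^{-1}\|h\|_{r+2})=O(16^{\ell+\nu}\kappa\|h\|_{r+2}).$$
The sequence of edges of this kind used for $v\to v'$ depends only on the label $\tau$. So the affine parts add up to a function $E_\tau(a(v),a(v'))$.

On an edge of the second kind, the frame is $p+L\big((\beta,\beta)+16^{-\nu}\zeta\big)$. The sequence of these edges, and the corresponding $p$ and $L$, depend only on the subroutine and its input. The input is the stack for $\sigma$ and the record for $C^{\pm1}$. Moreover $\|L\|=O(\kappa)$ and $\|L\|\,\|L^{-1}\|=O(16^\ell)$.

Expand to first order at $p$. The error of the call is an affine function of $(\beta,\zeta)$ that depends only on the subroutine and its input. The remainder is again $O(16^{\ell+\nu}\kappa\|h\|_{r+2})$ per edge.

By Proposition 3.1(d), all remainders together contribute $O(\kappa\delta^{-c''}\|h\|_{r+2})$, where $c''$ depends only on $c$. Take $\kappa=\delta^{c''+m_1}$. This fixes an exponent $c_1$, independent of $m$, that bounds the main terms, the inverse derivatives and the lengths.

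The balanced labels remove the terms in $\beta$. What remains of the second kind is a uniform error. In it, $\sigma^{\pm1}$ has a field determined by the stack, $C^{\pm1}$ has a field determined by the record, and the other gates have none. By Proposition 3.1, this contributes a coboundary, with one field for each stack, plus $O(\delta^{m-c_1-1}\|h\|_{r+2})$. The extra factor $\delta^{-1}$ accounts for the rescaling at tests. This proves (5). ∎

### 3.3. Making a machine simulate itself

Fix a machine $\mathcal T$, which will carry the computation of interest. Call a node *terminal* if it has no outgoing edge.

We form $\mathcal M$ from $\mathcal H$ as follows. For each node $v$ of $\mathcal T$, add two nodes $v$ and $v^+$. For each edge $u\to v$ of $\mathcal T$, add an edge $u\to v^+$ with the same label.

- If $v$ is not terminal, it is an entry. Add a path from $v^+$ to $A'_{\mathrm{in}_v}$ that realizes the chart $\iota_v$ defined below, by contractions and pushes.
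- If $v$ is terminal, it is an exit. Add paths from $v^+$ and from $A_{\mathrm{out}_v}$ that contract by $2^{-8}$, translate by $(0,1)$ and $(0,-1)$ respectively, and merge into $v$.

**Proposition 3.3.** *The parameters and an integer $r$ can be chosen so that, for infinitely many $n$, the machine $\mathcal M$ simulates itself and*
$$\|\mathcal Lh+\partial\Psi(h)\|_r=O(\delta^3\|h\|_{r+2}), \tag{7}$$
*where $\Psi$ is a bounded linear map into families of polynomial fields. The frames take values in the interiors of the domains and have derivative $O(\delta)$ in $C^r$. The inverses of their derivatives, and the lengths of the paths, are $O(\delta^{-c_2})$ with $2c_2<r$.*

*Proof.* We build a chain of simulations: $\mathcal H\subset\mathcal M$ simulates a program $\mathcal P$, which simulates a machine $\mathcal M^\flat$, which simulates $\mathcal M$.

**Shrinking the tests.** Consider the odd function
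$$\omega(y)=5y+\frac{16}{3+y}-\frac{16}{3-y}.$$
It satisfies
$$\omega(y)-y=\frac{4y(1-y^2)}{9-y^2},\qquad 1-\omega(y)=\frac{(1-y)^2(5y+9)}{9-y^2}.$$
So $\pm1$ is a superattracting fixed point that attracts $\pm(0,1]$.

The word $(T^2MT^{-1})U^{-16}(T^2MT^{-1})^{-1}$ adds $16/(3+y)$ to $x$. Its conjugate by $\sigma^2$ subtracts $16/(3-y)$. Hence the following maps are words:
$$F_0=(2^{-k}x,\ y/128),\qquad F_i=\big(-2^{-2^{i+k}}y,\ x+\omega(y)\big)\quad(i\ge1).$$
Take $k$ to be a large absolute constant, and apply $F_0,F_1,\dots$ on a small complex neighborhood of the domain of a test. The distance $d_i$ from $y$ to $\pm1$ becomes small, and from then on $d_{i+1}\le3d_i^2+2^{1-2^{i+k}}$.

After $\log_2n+O(1)$ steps we obtain a word $F$ that maps this neighborhood to within $\delta$ of $(0,\pm1)$. By the Cauchy estimates, its frames have bounded derivatives and $DF=O(\delta)$. Their Jacobians are bounded below by an absolute power of $\delta$.

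Let $\mathcal M^\flat$ be $\mathcal M$ with every test $t$ replaced by $FtF^{-1}$. The word $F$ is shared at a split, and $F^{-1}$ is shared at a merge. The tests of $\mathcal M^\flat$ are needed only within $\delta$ of $(0,\pm1)$.

**The program.** To an edge $u\to v$ of $\mathcal M^\flat$ we attach words $w,\bar w$ as follows. Let $G_\pm$ be multiplication by $\delta^{-1}$ followed by $T^{\mp1}$. For a test $t$, read the letter $I$ as $G_\pm^{-1}tG_\pm$.

| label | $w$ | $\bar w$ |
|---|---|---|
| gate $\tau$ | $w_\tau w_C$ | $\bar w_C\bar w_\tau$ |
| identity | $w_C$ | $\bar w_C$ |
| $\mathsf s_\pm$ | $\mathsf s_\pm G_\pm w_IG_\pm^{-1}w_C$ | $\bar w_C$ |
| $\mathsf m_\pm$ | $w_CG_\pm w_IG_\pm^{-1}\mathsf m_\pm$ | $\bar w_C$ |

Form $\mathcal P$ by replacing the edge with a path that spells $\hat w$, where $C^{\pm1}$ are identity edges. Then $\mathcal P$ simulates $\mathcal M^\flat$ with the charts $\iota$.

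A node of the path has address $(u,b)$ on the unprimed side and $(v,b)$ on the primed side. The endpoints have $b=0$. Nodes interior to the five factors have the labels (4), where $\pi$ names the label of the edge and the position. The four junctions have labels $b_1,b_2,-b_1,-b_2$, with new values $b_1,b_2$.

All addresses are distinct. At each position, the labels before the letter add up to zero, and so do the labels after it.

The chart $\iota_v$ of a node $v$ of $\mathcal M$ is now determined. It is (6), with the address $(v,0)$ and $\zeta=\delta^2p$.

**Self-reference.** A node of $\mathcal M$ is named by boundedly many items of three sorts: positions in the words of Proposition 3.1, prefixes of labels, and counters of size $O(n)$. The same is true of $\mathcal P$. The first two sorts take an absolute multiple of $n$ bits. The parameters $c,m_1,m$ and the machine $\mathcal T$ affect only $O(\log n)$ further bits.

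Adjacent nodes are found by updating these names. So, for large $n$, the names and the work space fit in $cn$ bits, with an *absolute* constant $c$.

The machine $\mathcal M$ depends on the text $d$ only through the digits pushed on the entry paths. Hence a single algorithm, given any text $d$ and the number $n$ as part of its input, computes the edges of the corresponding $\mathcal P$. Let $d$ be the text of this algorithm. Then $\mathcal P$ is a program, and $\mathcal M$ simulates itself.

**The estimate.** By Proposition 3.1(d) and the bounds for $F$ and $G_\pm$, there is an absolute $c_0\ge1$ with the following property. Passing an arbitrary error from $\mathcal P$ or $\mathcal M^\flat$ to $\mathcal M$, or from $\mathcal P$ to the word $I$, multiplies its $C^r$ norm by $O(\delta^{-c_0})$.

Choose the parameters in this order:
$$m_1=c_0+3,\qquad c_1\text{ from Proposition 3.2},\qquad m=c_1+2c_0+3 .$$
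This fixes $c_2$. Then take $r\ge r_0(m)$ with $r>2c_2$.

The remainder in (5) contributes $O(\delta^3\|h\|_{r+2})$. In the affine term of (5), the balanced labels may be replaced by $0$. What is left on the path of $u\to v$ is a uniform error. A letter $\tau$ has the field $E_\tau((u,0),(u,0))$ on one side and $E_\tau((v,0),(v,0))$ on the other. These fields depend only on the node, and not on the edge.

By Proposition 3.1(a),(b), the words $w_\tau$ and $w_C$ therefore contribute a coboundary plus a small error. For a test $t$, formula (2) gives
$$E(tG_\pm w_IG_\pm^{-1})=E(G_\pm w_IG_\pm^{-1}t)=G_\pm^*E(Iw_I).$$
This is small by (c), because the points being tested are sent to within $\delta$ of $0$. On $\mathcal M$ the total is $O(\delta^{m-c_1-2c_0}\|h\|_{r+2})$, which proves (7).

Finally, the frames from $\mathcal M$ into $\mathcal P$ have derivative $O(\delta)$, also in the rescaled coordinates at tests. The frames from $\mathcal P$ into $\mathcal H$ have bounded derivatives and take values in the interiors of the domains. All the estimates also hold on slightly larger domains. ∎

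### 3.4. Ensuring that perturbations decay

Let $h$ be a small perturbation of $\mathcal M$, and put $\varepsilon=\|h\|_r$. Extend $h$ to the plane and smooth it at scale $\delta$, with a kernel whose moments of orders $1,\dots,r$ vanish. The result $\bar h$ satisfies
$$\|\bar h\|_{r+2}=O(\delta^{-2}\varepsilon),\qquad\|h-\bar h\|_i=O(\delta^{r-i}\varepsilon)\quad(0\le i\le r).$$
Use the corrected charts $\chi_v=\iota_v\circ(\mathrm{id}+\Psi_v(\bar h))$. In these charts, the perturbed path of an edge $e$ with label $\tau$ has the form $\tau\circ(\mathrm{id}+(\mathcal Rh)_e)$. This defines the *renormalization* $\mathcal Rh$, which is again a perturbation of $\mathcal M$.

**Proposition 3.4.** *For every $\theta>0$, the integer $n$ can be chosen so that $\|\mathcal Rh\|_r\le\theta\|h\|_r$ for all sufficiently small $h$.*

*Proof.* Write $O_n$ for $C^r$ bounds whose constants may depend on $n$. Let $\Phi_k$ be the frames of the path of $e$, with the chart included. In the uncorrected charts, the perturbed path is the composition of the maps
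$$\Phi_k^{-1}\circ(\mathrm{id}+h_k)\circ\Phi_k=\mathrm{id}+\Phi_k^*h_k+O_n(\varepsilon^2),$$
followed by $\tau$. No derivative is lost here, because the $\Phi_k$ are smooth. Hence
$$(\mathcal Rh)_e=(\partial\Psi(\bar h))_e+\sum_k(\Phi_k^*h_k)\circ(\mathrm{id}+g_k)+O_n(\varepsilon^2),\qquad g_k=O_n(\varepsilon).$$

Split $h$ as $\bar h+(h-\bar h)$. The part $\bar h$ has extra derivatives, so for it we may drop $g_k$ at the cost of $O_n(\varepsilon^2)$. By (7), this part and the coboundary contribute $O(\delta^3\delta^{-2}\varepsilon)$.

Every derivative of $\Phi_k$ is $O(\delta)$, so the chain rule gives $\|(h_k-\bar h_k)\circ\Phi_k\|_r=O(\delta^r\varepsilon)$. Once $\varepsilon$ is small, composition with $\mathrm{id}+g_k$ changes $C^r$ norms by a bounded factor. So the other part contributes $O(\delta^{r-2c_2}\varepsilon)$.

Altogether $\|\mathcal Rh\|_r=O(\delta\varepsilon)+O_n(\varepsilon^2)$. Choose $n$ large, and then $\varepsilon$ small. ∎

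**Corollary 3.5.** *Let $0<\theta<1$ and choose $n$ as above. For every sufficiently small $h$ there are maps $g_{k,e}$, for $k\ge0$ and edges $e$ of $\mathcal T$, that are $\theta^{k+1}$-close in $C^1$ to the label of $e$ on $D_e\cap[-32,32]^2$ and have the following property. Run $\mathcal T$ from $(v,p)$, using $g_{k,e}$ at time $k$.*

1. *If the run is infinite, so is the orbit of $(v,p)$ under the perturbed $\mathcal M$.*
2. *If the run reaches a terminal node, that orbit reaches the same node.*

*Proof.* Call the machine perturbed by $\mathcal R^kh$ *level $k$*. The corrected charts carry each orbit at level $k+1$ to a subsequence of an orbit at level $k$.

Let $e:u\to v$ be an edge of $\mathcal T$ with $v$ not terminal. At level $k$, a point $(u,p)$ follows $e$, the entry path of $v$, and one word $\hat w_C$. It arrives at a point that we write as $\chi_v(g_{k,e}(p))$. This path has a fixed length, and without perturbation $g_{k,e}$ is the label of $e$. So $g_{k,e}$ differs from that label by $O_n(\theta^k\|h\|_r)$, which is at most $\theta^{k+1}$ for small $h$.

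The orbit then continues at level $k+1$ from $(v,g_{k,e}(p))$. This proves 1.

If $v$ is terminal, let $g_{k,e}$ be the label of $e$. The orbit reaches $v$ at level $k$. If $k>0$, the corresponding point at level $k-1$ follows $\hat w_C$ to $A_{\mathrm{out}_v}$, and then reaches $v$. Repeating this down to level $0$ proves 2. ∎

### 3.5. Encoding the halting problem

We now take $\mathcal T$ to be the following machine, with terminal nodes *accept* and *reject*.

1. Push $\dashv$ onto $x$.
2. Pop a digit from $y$. If it is $0$, push the symbol $1$ onto $x$ and repeat this step.
3. If the digit is $-1$, multiply $y$ by $8$. Accept if $y$ is positive, and reject if it is negative.
4. If the digit is $1$, push $\#$ onto $x$ and repeat the following. With $0^l\#1^i\dashv$ on the stack, use Lemma 2.1 to compute into a temporary flag whether the $i$th Turing machine halts within $l$ steps. Pop the flag. Accept if the answer is yes, and otherwise push $0$.

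Paths that meet are made to end by pushing distinct symbols, so this is a machine. It uses only $\sigma^{\pm1},B^{\pm1},T^{\pm1}$, identities and tests.

Fix a small $\theta$ and construct $\mathcal M$. Place disjoint copies of $[-512,512]^2$ in the open disc by rational similarities, one for each node of $\mathcal M$. On the domain of each edge, let $f_0$ be its label. On the squares of *accept* and *reject*, let $f_0$ be the contraction towards $(400,400)$ with ratio $1/16$ and $1/32$ respectively.

These are finitely many orientation-preserving embeddings of disjoint closed rectangles, and their images are disjoint. By the disc theorem [Hir76, Ch. 8], they extend to a diffeomorphism $f_0$ that is joined to the identity by an isotopy supported in the open disc.

Every $f$ that is $C^r$-close to $f_0$ restricts to a small perturbation of $\mathcal M$. It has two hyperbolic sinks, which attract the two terminal squares. Let $W_f$ be the basin of the accepting sink.

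**Lemma 3.6.** *Let $\theta$ be small enough. For every $f$ near $f_0$ there is $y_0$ with $|y_0|\le1/32$ such that, for all $i\ge0$ and $|x|\le16^{-i}$, the point $(x,\,y_0+16^{-i}t)$ of the initial node*

- *lies in $W_f$ if $1/1000\le t+1\le1/8$;*
- *does not lie in $W_f$ if $-1/8\le t+1\le-1/1000$;*
- *lies in $W_f$ exactly when $i\in\mathbf H$, if $|t-1|\le1/8$.*

*Proof.* By Corollary 3.5, it suffices to follow the run of $\mathcal T$. On $|x|\le3$, $|y|\le1/4$, the $l$th turn of step 2 is $O(\theta^l)$-close in $C^1$ to an affine map that contracts $x$ and multiplies $y$ by $16$.

Consider the $y\in[-1/8,1/8]$ for which the run from $(0,y)$ first leaves the strip $|y|\le1/8$ upwards, and those for which it first leaves downwards, observed after each turn. These form two disjoint non-empty open sets. So the run from some $(0,y_0)$ never leaves the strip. By expansion, its $y$-coordinates are all $O(\theta)$.

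For $|t|\le2$, let $\Delta_l$ be the difference between the runs from $(x,y_0+16^{-i}t)$ and from $(0,y_0)$ after $l$ turns. In the maximum norm, $|\Delta_l|\le(16+O(\theta^l))|\Delta_{l-1}|$. Hence $|\Delta_l|\le3\cdot16^{l-i}$ for $l\le i$, and the second components satisfy
$$\Delta_l^y=16\Delta_{l-1}^y+O(\theta^l16^{l-i}).$$
So the run makes $i$ turns and then has $y=t+O(\theta)$. Step 3 tests the number $128(t+1)+O(\theta)$. Since $128/1000>1/8$, the first two claims follow.

If $|t-1|\le1/8$, the run enters step 4 with $1^i\dashv$ on the stack. Each letter changes scales by a factor of at most $2$. So the error at time $k$ moves the tails by at most $(2\theta)^{k+1}$, and the total displacement is $O(\theta)$. The tails stay in $[-4,4]$, and every test has its intended outcome. The run accepts if $i\in\mathbf H$, and is infinite otherwise. ∎

*End of the proof of Theorem B.* By Lemma 3.6, there is $c_3>0$ with the following property. Suppose that $|t-1|\le1/10$ or $1/900\le|t+1|\le1/10$. Then $d_{W_f}(0,y_0+16^{-i}t)$ is either $0$ or at least $c_316^{-i}$. So an approximation of $d_{W_f}$ classifies such a point correctly as inside or outside $W_f$.

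We compute rationals $\tilde y_i$ with $|\tilde y_i-y_0|\le16^{-i}/32$, starting from $\tilde y_0=0$. Given $\tilde y_i$, classify the points $(0,\tilde y_i+16^{-i}s)$, where $s$ runs over a grid of step $1/2048$ in $|s+1|\le1/16$.

The first point is classified as outside and the last as inside. So some point classified as outside is followed by one classified as inside. That point has
$$|t+1|\le\frac1{900}+\frac1{2048}<\frac1{512}.$$
Adding $16^{-i}$ to its second coordinate gives $\tilde y_{i+1}$.

Finally, classifying $(0,\tilde y_i+16^{-i})$ decides whether $i\in\mathbf H$. ∎

The same oracle machine works for every $f\in\mathcal U$, whether or not $f$ is computable.

## 4. Proof of Theorem A – robust non-computability in the continuous-time case

**Theorem A.** *There is a non-empty $C^r$-open set of vector fields on the closed unit ball of $\mathbb R^3$, pointing inwards along the boundary, each of which has a hyperbolic sink whose basin computes the halting problem.*

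*Proof.* Take an isotopy from the identity to $f_0$ that is stationary for $t\in[0,1/2]$ and near $t=1$. It gives a smooth vector field on the solid torus $\mathbb D\times\mathbb R/\mathbb Z$. This field equals $\partial_t$ on $\mathbb D\times[0,1/2]$, and its return map to $\mathbb D\times\{0\}$ is $f_0$.

Over the squares of *accept* and *reject*, replace $\partial_t$ by
$$(1-\varphi)\,\partial_t+\varphi\cdot(p_0-p),\qquad p_0=(0,0,1/4).$$
Here $\varphi$ is a bump function, supported in the open square times $(0,1/2)$ and equal to $1$ on $[-256,256]^2\times[1/8,3/8]$. Then $p_0$ is a hyperbolic sink that attracts $[-256,256]^2\times\{0\}$. The return maps on the domains of the edges do not change.

Embed the solid torus in the open ball, sending $\mathbb D\times\{0\}$ into a coordinate plane by a rational similarity. Extend the field so that it points inwards along the boundary.

For a $C^r$-close field, the two sinks persist and still attract the points that arrive at the terminal nodes. The return maps on the domains of the edges form a $C^r$-small perturbation of $\mathcal M$. So Lemma 3.6 holds for the intersection of the basin with the section.

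The basin is invariant, and the flow is transverse to the section. If the basin contains a small disc of the section, it therefore contains a concentric ball of comparable radius. The decoding at the end of Section 3 now applies, with a smaller $c_3$. ∎

**Corollary 4.1.** *For some $d$, there is a non-empty open set of coefficients for which the polynomial vector field of degree at most $d$ has a non-computable basin in the ball. This set contains rational points and has positive Lebesgue measure. For almost every point in it, the basin is not computable even from an oracle for the coefficients.*

*Proof.* Polynomial fields are $C^r$-dense on the ball, and the $C^r$ norm depends continuously on the coefficients. By Sacks' theorem [Sac63], the oracles that compute a given non-computable set, here $\mathbf H$, have measure zero. ∎

**Remark 4.2.** Theorem A fails in the plane. By Peixoto's density theorem [Pei59], every non-empty $C^r$-open set of inward-pointing fields on a disc contains a structurally stable polynomial field with rational coefficients. Its basins are computable by [GZ24, Theorem C]. Theorem B likewise fails in dimension one, where Morse–Smale diffeomorphisms are dense.

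## 5. Proof of Theorem C – non-computability is typical in the absolute Newhouse domain

A basic hyperbolic set of a surface diffeomorphism is *wild* if its stable and unstable manifolds have persistent tangencies. The *absolute Newhouse domain* is the open set of diffeomorphisms that have a wild set containing both an area-contracting and an area-expanding periodic orbit.

A *renormalized iteration* of $f$ is a map $\psi^{-1}\circ f^k\circ\psi$ of the unit disc into $\mathbb R^2$, where $\psi$ is a $C^r$ chart. Turaev [Tur15, Theorem 3] proved the following for every $r\ge2$. For a $C^r$-generic $f$ in the absolute Newhouse domain, the renormalized iterations of $f$ are $C^r$-dense among the orientation-preserving embeddings of the disc in $\mathbb R^2$.

**Theorem C.** *Let $S$ be a closed surface with a computable atlas and metric, such as the sphere or the torus, and let $r$ be as in Theorem B. Every $f$ in an open and dense subset of the absolute Newhouse domain of $\operatorname{Diff}^r(S)$ has an attracting hyperbolic periodic orbit whose basin computes the halting problem.*

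*Proof.* The proof of Theorem B uses only the restriction of the map to finitely many rectangles in the open disc. Consider the set of $f$ that have a renormalized iteration sufficiently $C^r$-close to $f_0$ on these rectangles. This set is open. By Turaev's theorem it is dense in the absolute Newhouse domain.

Fix such an $f$. Closeness to $f_0$ is also an open condition on $\psi$, so we may take $\psi$ computable.

The two sinks of $\psi^{-1}f^k\psi$ give attracting periodic orbits of $f$. These orbits are distinct, because $f^k$ has different multipliers on them. Let $W$ be the basin of the accepting orbit.

Every point of $W$ converges under $f^k$. An infinite orbit of the perturbed machine changes square at every step, so it does not converge. Hence Lemma 3.6 holds for $\psi^{-1}(W)$. Since $\psi$ is computable and bi-Lipschitz on the disc, the decoding at the end of Section 3 decides $\mathbf H$ from $d_W$. ∎

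## References

[AB01] E. Asarin, A. Bouajjani. Perturbed Turing machines and hybrid systems. *Proc. LICS*, 2001.

[Ben73] C. H. Bennett. Logical reversibility of computation. *IBM J. Res. Develop.* 17, 1973.

[BGH13] O. Bournez, D. S. Graça, E. Hainry. Computation with perturbed dynamical systems. *J. Comput. System Sci.* 79, 2013.

[BGR12] M. Braverman, A. Grigo, C. Rojas. Noise vs computational intractability in dynamics. *Proc. ITCS*, 2012.

[BHC04] K. R. Brown, A. W. Harrow, I. L. Chuang. Arbitrarily accurate composite pulse sequences. *Phys. Rev. A* 70, 2004.

[CMPP21] R. Cardona, E. Miranda, D. Peralta-Salas, F. Presas. Constructing Turing complete Euler flows in dimension 3. *Proc. Natl. Acad. Sci. USA* 118, 2021.

[CR24] J. Cotler, S. Rezchikov. Computational dynamical systems. arXiv:2409.12179.

[DRS12] B. Durand, A. Romashchenko, A. Shen. Fixed-point tile sets and their applications. *J. Comput. System Sci.* 78, 2012.

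[Gác01] P. Gács. Reliable cellular automata with self-organization. *J. Stat. Phys.* 103, 2001.

[GCB08] D. S. Graça, M. L. Campagnolo, J. Buescu. Computability with polynomial differential equations. *Adv. Appl. Math.* 40, 2008.

[GZ15] D. S. Graça, N. Zhong. An analytic system with a computable hyperbolic sink whose basin of attraction is non-computable. *Theory Comput. Syst.* 57, 2015.

[GZ24] D. S. Graça, N. Zhong. Robust non-computability of dynamical systems and computability of robust dynamical systems. *Log. Methods Comput. Sci.* 20(2):19, 2024.

[Hir76] M. W. Hirsch. *Differential Topology*. Springer, 1976.

[KV09] K. Khodjasteh, L. Viola. Dynamical quantum error correction of unitary operations with bounded controls. *Phys. Rev. A* 80, 2009.

[LMT00] K.-J. Lange, P. McKenzie, A. Tapp. Reversible space equals deterministic space. *J. Comput. System Sci.* 60, 2000.

[Moo91] C. Moore. Generalized shifts: unpredictability and undecidability in dynamical systems. *Nonlinearity* 4, 1991.

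[Moo98] C. Moore. Finite-dimensional analog computers: flows, maps, and recurrent neural networks. In *Unconventional Models of Computation*, Springer, 1998.

[Pei59] M. M. Peixoto. On structural stability. *Ann. of Math.* 69, 1959.

[RY26] C. Rojas, M. Yampolsky. The computational capacity of the logistic family. arXiv:2611.03028.

[Sac63] G. E. Sacks. *Degrees of Unsolvability*. Princeton University Press, 1963.

[Tur15] D. Turaev. Maps close to identity and universal maps in the Newhouse domain. *Comm. Math. Phys.* 335, 2015. Theorem numbers refer to arXiv:1009.0858.

[Zho09] N. Zhong. Computational unsolvability of domains of attraction of nonlinear systems. *Proc. Amer. Math. Soc.* 137, 2009.
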